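\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\CP{\mathbb{CP}}
\def\FF{\mathbb F}
\def\CC{\mathcal C}
\def\pt{\partial}
\def\vp{\varphi}
\DeclareMathOperator\GG{G}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\Sp{Sp}

\begin{document}
\title{Conifold transitions along the Laplacian flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laplacian flow of closed $\GG_2$ structures on a compact $7$-manifold can pass through a conical singularity and continue on a manifold with different Betti numbers, and that the initial value does not determine the new topology. To this end we find all asymptotic cones of $\SU(3)$-invariant expanders on $\Lambda^2_-\CP^2$, which proves the matching conjecture of Haskins, Juneman and Nordstr\"om. We also show that any asymptotically conical expander, stable or not, can be used to start the flow from a compact space with the corresponding conical singularity.
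\end{abstract}

\maketitle

\section{Introduction}

This article is about continuing the Laplacian flow of closed $\GG_2$ structures past a singular time. If the flow is to produce metrics with holonomy $\GG_2$ from general initial data, one has to know which surgeries it performs and whether they are canonical.

Haskins, Juneman and Nordstr\"om \cite{HJN} proposed such a surgery: a coassociative $\CP^2$ shrinks to a point, and a topologically different $\CP^2$ grows out of that point. This is the $\GG_2$ conifold transition of Atiyah and Witten \cite{AW}. The proposal rests on their conjecture that a certain expanding soliton exists. We prove the conjecture and show that the transition takes place on compact manifolds. As a consequence, a single Laplacian flow can have two continuations which live on manifolds that are not homotopy equivalent.

\medskip

A $\GG_2$ structure on a $7$-manifold is a positive $3$-form $\vp$. It determines a metric $g_\vp$, and it is torsion-free if it is closed and coclosed. Bryant's Laplacian flow \cite{Bryant} is the equation
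\begin{equation}\label{flow}
 \pt_t\vp=\Delta_\vp\vp,\qquad d\vp=0 .
\end{equation}
On compact manifolds, short-time existence and uniqueness are due to Bryant and Xu \cite{BX}. Lotay and Wei \cite{LW} showed that torsion-free structures are dynamically stable. Khan \cite{Khan} has recently treated smooth asymptotically conical (AC) initial data.

The expected local models for singularities and their resolutions are solitons, that is, closed $\GG_2$ structures satisfying
\begin{equation}\label{soliton}
 \Delta_\vp\vp=\lambda\vp+\mathcal L_X\vp
\end{equation}
for a constant $\lambda$ and a vector field $X$. An AC shrinker ($\lambda<0$) flows into its asymptotic cone, and an AC expander ($\lambda>0$) flows out of it.

The flag manifold $\FF=\SU(3)/T^2$ has three homogeneous fibrations over $\CP^2$, whose fibres are $2$-spheres $S_1,S_2,S_3$. Collapsing the $j$th family of spheres at the inner end of $(0,\infty)\times\FF$ gives a manifold $N_j\cong\Lambda^2_-\CP^2$. The invariant closed $\GG_2$ cones $\CC_q$ over $\FF$ are indexed by the ratios $q=(q_1:q_2:q_3)$ of the areas of the $S_j$, and $\CC_q$ is torsion-free only for $q=(1:1:1)$. The following is known.

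\begin{thm}[{\cite[Theorem D]{HN}, \cite[Theorem B and \S1.3]{HJN}}]\label{thm-known}
There is an invariant AC shrinker on $N_1$ with cone $\CC_{(4:1:1)}$. The cones of the $\SU(3)\times\Z_2$-invariant AC expanders on $N_1$ are exactly the $\CC_q$ with $q_1<q_2=q_3$.
\end{thm}

None of these expanders matches the shrinker, even after permuting indices. The conjecture in \cite[\S1.3]{HJN} is that a matching expander exists on $N_2$ and on $N_3$ once the $\Z_2$ symmetry is dropped. Our first result contains this as a special case.

\begin{thm}\label{thm-exp}
There is an $\SU(3)$-invariant AC expander on $N_j$ with asymptotic cone $\CC_q$ if and only if $q_j<\max\{q_1,q_2,q_3\}$.
\end{thm}

We next turn to compact manifolds. By a \emph{conifold} we mean a compact space with a closed $\GG_2$ structure and one conical singularity. The precise meaning of this, and of a flow which \emph{tends to} a conifold and is \emph{modelled on} a soliton, is given in \S\ref{sec-prelim}. The convergence is smooth away from the singular point and Gromov--Hausdorff globally, with curvature bounded by $C/|t|$. Our main result is as follows.

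\begin{thm}\label{thm-main}
There are compact $7$-manifolds $M_1,M_2,M_3$ with
\begin{equation}\label{betti}
 b_2(M_1)-1=b_2(M_2)=b_2(M_3)
\end{equation}
which have the following property. Whenever $\{i,j,k\}=\{1,2,3\}$, there are $T>0$ and Laplacian flows on
\[
 M_i\times[-T,0),\qquad M_j\times(0,T],\qquad M_k\times(0,T]
\]
which all tend to the same conifold as $t\to0$. The first is modelled on the shrinker of Theorem \ref{thm-known}, and the other two on expanders from Theorem \ref{thm-exp}.

If \eqref{betti} is not required, then $M_1$ may be any compact manifold with a closed $\GG_2$ structure that contains a positive coassociative $\CP^2$.
\end{thm}

Positivity is a condition on orientations, explained in \S\ref{sec-proof}. For $i=1$, both continuations change the topology. For $i=2$, the two continuations have different Betti numbers. The part of the theorem concerning $t>0$ comes from a general statement.

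\begin{thm}\label{thm-out}
Suppose that the cone of a conifold is the asymptotic cone of an AC expander $N$. Then the resolution of the conifold by $N$ carries a Laplacian flow, defined for $t\in(0,T]$, which tends to the conifold as $t\to0$ and is modelled on $N$.
\end{thm}

No symmetry or stability of $N$ is assumed here. Together with Theorem \ref{thm-exp}, this has an immediate consequence.

\begin{corr}
Every conifold whose cone is $\CC_q$ with $q\neq(1:1:1)$ is the limit as $t\to0^+$ of a Laplacian flow on a smooth compact manifold.
\end{corr}

Our construction of flows on compact manifolds takes its plan from the stability proof of Lotay and Wei \cite{LW}. They fix the gauge relative to the background structure, so that an exact perturbation solves a heat equation with an exact nonlinear term. They then obtain decay from a spectral gap, and use the decay to remove the gauge. Their gap is the first eigenvalue of the Hodge Laplacian on exact forms. Our background is a soliton with large torsion, for which no such positivity is available. However, the self-similar evolution operator has small essential spectral radius. Its spectrum therefore has gaps, and any suitable gap will do, because we are free to choose the finitely many modes on the wrong side of it. We work with a $2$-form potential, as Bedulli and Vezzoni do in \cite{BV}. Theorem \ref{thm-exp} is proved separately, by a shooting argument in two parameters.

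Several results for other flows served as models. For Ricci flow, matching shrinkers and expanders were found by Feldman, Ilmanen and Knopf \cite{FIK}, and Angenent and Knopf \cite{AK} obtained topologically distinct continuations on noncompact manifolds. Gianniotis and Schulze \cite{GS} started the Ricci flow from positively curved conical singularities, using the stability of the relevant expanders. Stolarski \cite{Stolarski} realised AC shrinkers as singularities of compact Ricci flows, and the case $t<0$ of Proposition \ref{prop-glue} is the analogue of his theorem. For mean curvature flow, see \cite{CDS,LZ}. We do not prove that our expanders are unique, or that the transition occurs for an open set of initial values.

\medskip

The article is organised as follows. In \S\ref{sec-prelim} we fix definitions and recall the invariant soliton equations. In \S\ref{sec-ode} we estimate their solutions and prove Theorem \ref{thm-exp}. In \S\ref{sec-glue} we solve the flow near the singular time, on either side of it, and prove Theorem \ref{thm-out}. In \S\ref{sec-proof} we construct compact conifolds and prove Theorem \ref{thm-main}.

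\section{Preliminaries}\label{sec-prelim}

We use the conventions of \cite{Bryant}. In particular, the map $\beta\mapsto *(\beta\wedge\vp)$ is $2$ on $\Lambda^2_7=\{V\lrcorner\vp\}$ and $-1$ on $\Lambda^2_{14}$. Put $\tau(\vp)=d^*_\vp\vp=-*_\vp d*_\vp\vp$, so that $\Delta_\vp\vp=d\tau(\vp)$ for closed $\vp$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$.

We need the gauge-fixing identity of \cite{BX} at the level of $2$-forms.

\begin{lem}\label{lem-lin}
Let $\vp$ be a closed $\GG_2$ structure. Write a $3$-form as $\theta=f\vp+*(\gamma\wedge\vp)+\theta_{27}$, where $\gamma=\gamma(\theta)$ is a $1$-form, and define $V(\theta)$ by $V(\theta)\lrcorner\vp=\frac73\nabla f\lrcorner\vp+6\pi_7d\gamma$. Then
\[
 D_\vp\tau(\theta)+V(\theta)\lrcorner\vp-2d\gamma(\theta)=-d^*\theta+\Phi(\theta),
\]
where $\Phi(\theta)$ is a universal algebraic expression, bilinear in $\tau(\vp)$ and $\theta$.
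\end{lem}

\begin{proof}
The derivative of $\vp\mapsto *_\vp\vp$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$. Hence, modulo terms of the type $\Phi$,
\[
 D_\vp\tau(\theta)+d^*\theta=\tfrac73d^*(f\vp)+2d^*{*}(\gamma\wedge\vp).
\]
Now $d^*(f\vp)=-\nabla f\lrcorner\vp+f\tau(\vp)$ and $d^*{*}(\gamma\wedge\vp)=-*(d\gamma\wedge\vp)=d\gamma-3\pi_7d\gamma$.
\end{proof}

A \emph{closed $\GG_2$ cone} is a manifold $\CC=(0,\infty)\times\Sigma$, with $\Sigma$ compact and radial coordinate $R$, together with a closed $\GG_2$ structure $\vp_\CC$ which is homogeneous of degree $3$ under dilations.

A soliton $(N,\vp,X,\lambda)$ with $\lambda\ne0$ is \emph{AC with cone $\CC$} if the complement of a compact set in $N$ is identified with an end $\{R>R_0\}$ of $\CC$ in such a way that
\begin{equation}\label{AC}
 X=-\tfrac\lambda3R\pt_R,\qquad |\nabla^k(\vp-\vp_\CC)|=O(R^{-2-k})\quad\text{as }R\to\infty,\text{ for all }k.
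\end{equation}
The flow of $X$ extends the identification to an open embedding of the whole of $\CC$ in $N$. We set $R=0$ on $N\setminus\CC$.

Rescale so that $\lambda=\pm\frac32$. Let $I=(0,\infty)$ for an expander and $I=(-\infty,0)$ for a shrinker. Let $\delta_a$ be the time $\log a$ flow of $-3X/\lambda$, which acts on $\CC$ as dilation by $a$. Then
\[
 \vp_N(t)=|t|^{3/2}\,\delta_{|t|^{-1/2}}^*\vp,\qquad t\in I,
\]
solves \eqref{flow}. Its natural length scale is
\[
 \rho=(R^2+|t|)^{1/2}.
\]
On $\{R^2\ge|t|\}$ we have $|\nabla^k(\vp_N(t)-\vp_\CC)|\lesssim|t|R^{-2-k}$. By the flow equation, $\vp_N(t)$ therefore extends smoothly to $t=0$ on $\CC$, with scale-invariant bounds on all space and time derivatives.

A \emph{conifold} with cone $\CC$ is a manifold $M^\circ$ with a closed $\GG_2$ structure $\vp_0$ such that the complement of a compact set is identified with $\{R<R_1\}\subset\CC$, and for some $\nu>0$
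\[
 |\nabla^k(\vp_0-\vp_\CC)|=O(R^{\nu-k})\quad\text{as }R\to0,\text{ for all }k.
\]
Its metric completion is compact and has one extra point. If $N$ is an AC soliton with cone $\CC$, the \emph{resolution by $N$} is the compact manifold $M$ obtained by gluing $\{R<R_1\}\subset N$ to $M^\circ$ along $\{0<R<R_1\}$. Put $I_T=I\cap[-T,T]$.

\begin{defn}\label{def-model}
A Laplacian flow $\vp(t)$ on $M\times I_T$ \emph{tends to $(M^\circ,\vp_0)$ and is modelled on $N$} if the following hold as $t\to0$.
\begin{enumerate}
\item For some open embedding $\iota:M^\circ\to M$, we have $\iota^*\vp(t)\to\vp_0$ in $C^\infty_{\rm loc}$.
\item $(M,g_{\vp(t)})$ converges to the completion of $M^\circ$ in the Gromov--Hausdorff sense, and $|Rm|\lesssim|t|^{-1}$.
\item For suitable base points, $(M,|t|^{-3/2}\vp(t))$ converges to $(N,\vp)$ in the smooth Cheeger--Gromov sense.
\end{enumerate}
\end{defn}

If flows for $t<0$ and for $t>0$ tend to the same conifold, then by (1) their pull-backs form one smooth solution on $M^\circ\times[-T,T]$.

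\medskip

We finish by recalling from \cite{CS,HN} the invariant structures on $(0,\infty)\times\FF$. There are invariant $2$-forms $\omega_1,\omega_2,\omega_3$ on $\FF$, with $\omega_j$ an area form on $S_j$, and an invariant $3$-form $\alpha$, such that $d\omega_j=\frac12\alpha$. For a curve $a(r)$ in $\R^3$ put
\begin{equation}\label{ansatz}
 \vp=d\Big(\sum a_i\omega_i\Big)=\sum p_i\,\omega_i\wedge dr+F\alpha,\qquad p_i=a_i',\quad F=\tfrac12\sum a_i .
\end{equation}
This is a closed $\GG_2$ structure whenever $p_1,p_2,p_3,F>0$, and by an invariant structure we always mean one of this form. The ray in the direction $q$ gives the cone $\CC_q$.

The parameter $r$ is arclength when $F^2=p_1p_2p_3$. In that case $\tau(\vp)=\sum\tau_i\omega_i$, where
\[
 \tau_i=p_i'+\frac{p_i}{F}\Big(2p_i-\sum_lp_l\Big).
\]
For $X=u\pt_r$, equation \eqref{soliton} with $\lambda\ne0$ becomes $\tau_i=\lambda a_i+up_i$, after adding to the $a_i$ constants with sum zero. Since $\sum\tau_i/p_i=0$, this is the system
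\begin{equation}\label{ode}
 a_i'=p_i,\qquad (\log p_i)'=\lambda\theta_i+u+\frac{\sum_lp_l-2p_i}{F},
\end{equation}
where $\theta_i=a_i/p_i$, $u=-\frac\lambda3\sum\theta_l$ and $F=(p_1p_2p_3)^{1/2}$. It implies $F'=\frac12\sum p_l$, and it is symmetric in the three indices.

By the smooth closure theorem \cite[Theorem B and \S6]{HN}, the solutions that define smooth solitons near the zero section of $N_1$ are parametrised by $b>0$ and $c\in\R$, with
\begin{equation}\label{init}
 \lambda a(0)=(0,c,-c),\qquad p_1=r^2+O(r^3),\qquad p_2(0)=p_3(0)=b^2 .
\end{equation}
Changing the sign of $c$ exchanges the indices $2$ and $3$. The shrinker of Theorem \ref{thm-known} has $\lambda=-9/(4b^2)$ and
\begin{equation}\label{shrinker}
 a_1=\frac{r^3}3,\qquad a_2=a_3=b^2r+\frac{r^3}{12},\qquad u=\frac{3r}{4b^2}+\frac{4r}{4b^2+r^2}.
\end{equation}
It satisfies \eqref{AC} for the coordinate $R=r+O(r^{-1})$ defined by $uR'=-\frac\lambda3R$.

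\section{Estimates for invariant expanders}\label{sec-ode}

In this section $\lambda=1$, and we study the maximal solution of \eqref{ode}--\eqref{init} for $b>0$ and $c\ge0$. We first identify the AC solutions. We then estimate their cones when $b$ is small, when $b$ is large and when $c$ is large. Theorem \ref{thm-exp} follows by a topological argument.

We begin with a uniform description near $r=0$. Let $L=\min\{1,b,b^2/c\}$.

\begin{lem}\label{lem-start}
The solution depends continuously on $(b,c)$. There is $r_0\approx L$ in its interval of existence at which
\[
 F\approx Lb^2,\qquad a_1\approx L^3,\qquad p_1/p_2\approx L^2/b^2,
\]
with constants independent of $b$ and $c$.
\end{lem}

\begin{proof}
Substitute $r=L\tilde r$, $p_1=L^2\tilde p_1$, $a_1=L\tilde a_1$, and for $j=2,3$ substitute $p_j=b^2\tilde p_j$, $a_j=b^2L^{-1}\tilde a_j$. Then $F=Lb^2\tilde F$ and $\theta_i=\tilde\theta_i/L$. With $\epsilon_1=L^2/b^2$ and $\epsilon_2=\epsilon_3=1$, the system becomes
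\begin{equation}\label{scaled}
 \tilde a_i'=L^2\tilde p_i,\qquad
 (\log\tilde p_i)'=\tilde\theta_i-\tfrac13\sum_l\tilde\theta_l+\frac{\sum_l\epsilon_l\tilde p_l-2\epsilon_i\tilde p_i}{\tilde F},
\end{equation}
with $\tilde a(0)=(0,\tilde c,-\tilde c)$ and $\tilde c=cL/b^2$. We regard $(L^2,\epsilon_1,\tilde c)$ as a free parameter in the compact cube $[0,1]^3$.

In the unknowns
\[
 y=\big(\log(\tilde p_1/\tilde r^2),\ \log\tilde p_2,\ \log\tilde p_3,\ \tilde a_1/\tilde r^2,\ \tilde a_2-\tilde c,\ \tilde a_3+\tilde c\big)
\]
the problem reads $\tilde ry'=H_0(y)+\tilde rH_1(\tilde r,y)$, $y(0)=0$. Here $H_0$ and $H_1$ are analytic, also in the parameters, $H_0(0)=0$, and $DH_0(0)$ has eigenvalues in $\{0,-1,-2\}$. No eigenvalue is a positive integer. This regular singular problem therefore has a unique smooth solution, which depends continuously on the parameters (see \cite[Theorem 4.7]{FH}). By compactness there is a uniform interval $[0,\tilde r_0]$ on which $\tilde p_1\approx\tilde r^2$ and $\tilde p_2\approx\tilde p_3\approx1$. Take $r_0=L\tilde r_0$.
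\end{proof}

Since $a_2$ is positive and increasing for $r>0$, we may use $\sigma=\log a_2$ as the independent variable. A dot denotes $d/d\sigma=\theta_2\,d/dr$. For $j\in\{1,3\}$ put
\[
 \xi_j=a_j/a_2,\qquad \eta_j=p_j/p_2 .
\]
By \eqref{ode}, $(\log\eta_j)'=\theta_j-\theta_2+2(p_2-p_j)/F$. Hence
\begin{equation}\label{xieta}
 \dot\xi_j=\eta_j-\xi_j,\qquad \dot\eta_j=-W(\eta_j-\xi_j)+\kappa\,\eta_j(1-\eta_j),
\end{equation}
where, using $p_2^3\eta_1\eta_3=F^2$,
\begin{equation}\label{kappaW}
 \kappa=\frac{2a_2}F=\frac4{1+\xi_1+\xi_3},\qquad W=\theta_2^2=\big(\tfrac14\kappa^2a_2\eta_1\eta_3\big)^{2/3}.
\end{equation}
This closed system is equivalent to \eqref{ode} on the domain $\eta_1,\eta_3,1+\xi_1+\xi_3>0$. Its advantage is that the two pairs $(\xi_j,\eta_j)$ interact only through the positive coefficients $\kappa$ and $W$.

\begin{lem}\label{lem-order}
For $r>0$ we have $0<\xi_1<\eta_1<1$ and $\xi_3\le\eta_3\le1$. Consequently $\xi_1$ and $\xi_3$ are nondecreasing, $\kappa$ is nonincreasing, $\kappa\ge\frac43$, $0<\theta_1<\theta_2$, and
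\begin{equation}\label{Wlower}
 W\ge\tfrac12(a_2\eta_1\eta_3)^{2/3}.
\end{equation}
\end{lem}

\begin{proof}
The condition $\xi_j<\eta_j<1$ is preserved by \eqref{xieta}. Indeed, $\dot\eta_j-\dot\xi_j>0$ if $\xi_j=\eta_j<1$, and $\dot\eta_j<0$ if $\xi_j<\eta_j=1$, while the equilibrium $(1,1)$ cannot be reached in finite time.

For $j=1$ the condition holds for small $r$ by \eqref{init}. For $j=3$ and $c>0$ it holds because $\xi_3\to-1$ and $\log\eta_3=-2cr/(3b^2)+O(r^2)$ as $r\to0$. If $c=0$, then $\xi_3=\eta_3=1$ by symmetry. The remaining claims follow from \eqref{kappaW} and $\theta_1/\theta_2=\xi_1/\eta_1$.
\end{proof}

Let $\mathcal A$ be the set of $(b,c)\in(0,\infty)\times[0,\infty)$ for which $a_3$ becomes positive. It is relatively open and contains the line $c=0$.

\begin{lem}\label{lem-AC}
If $(b,c)\in\mathcal A$, then the solution is an AC expander on $N_1$ with cone $\CC_{(\ell_1:1:\ell_3)}$, where $\ell_j=\lim\xi_j$. The functions $\ell_j$ are continuous on $\mathcal A$, and $0<\ell_1<1$, $0<\ell_3\le1$.
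\end{lem}

\begin{proof}
Once $\xi_3>0$, Lemma \ref{lem-order} confines $\xi_j$ and $\eta_j$ to a compact subset of $(0,1]$. So the solution exists for all large $\sigma$, and $W\approx e^{2\sigma/3}$. The differences $z_j=\eta_j-\xi_j=\dot\xi_j$ satisfy
\begin{equation}\label{z}
 \dot z_j=-(W+1)z_j+\kappa\eta_j(1-\eta_j).
\end{equation}
Thus $z=O(e^{-2\sigma/3})$, locally uniformly in $(b,c)$. This gives the existence, positivity and continuity of the limits.

Suppose that the derivatives of $z$ of order less than $k$ are $O(e^{-2\sigma/3})$. Since $e^{-2\sigma/3}W$ is a smooth function of $(\xi,\eta)$, differentiating \eqref{z} gives $z^{(k+1)}=-Wz^{(k)}+O(1+|z^{(k)}|)$. Hence $z^{(k)}=O(e^{-2\sigma/3})$, and by induction this holds for all $k$.

Next, $X(\sigma)=-\frac13(1+\xi_1/\eta_1+\xi_3/\eta_3)=-1+O(e^{-2\sigma/3})$. Define $R$ on the end by $X(\log R)=-\frac13$. Then $a$ is a constant multiple of $R^3(\ell_1,1,\ell_3)$ plus an error which is $O(R)$, together with all its derivatives under $R\pt_R$. As $|\omega_i|\approx R^{-2}$, this proves \eqref{AC}.

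Finally, $v=z_1/(1-\xi_1)$ lies in $(0,1)$ and satisfies $\dot v\le-(W+1)v+\kappa+v^2\le-Wv+\kappa$. So $v=-\frac{d}{d\sigma}\log(1-\xi_1)$ is integrable, and $\ell_1<1$.
\end{proof}

\begin{lem}[Large $c$]\label{lem-c}
There is $C_0$ such that $c<C_0\max\{b,b^2\}$ on $\mathcal A$. In particular, $L\approx\min\{1,b\}$ on $\mathcal A$.
\end{lem}

\begin{proof}
Put $D=-\theta_3$. We first show that the condition
\begin{equation}\label{trap}
 D>100\max\{1,\ \theta_2,\ p_2/F\}
\end{equation}
is preserved. While it holds, \eqref{ode} and Lemma \ref{lem-order} give
\begin{align*}
 (\log D)'&=-\frac1D+\frac{2D+\theta_1+\theta_2}3-\frac{p_1+p_2-p_3}F\ge\frac35D,\\
 (\log p_2)'&=\frac{D+2\theta_2-\theta_1}3+\frac{p_1+p_3-p_2}F\in\Big(0,\frac25D\Big).
\end{align*}
Thus $D$ and $DF/p_2$ increase. So does $D-100\theta_2$, because $\theta_2'=1-\theta_2(\log p_2)'\le1$. Hence a solution which satisfies \eqref{trap} at one point has $a_3<0$ throughout.

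Now consider \eqref{scaled} with parameters $(L^2,\epsilon_1,\tilde c)=(0,0,1)$, so that $\tilde a=(0,1,-1)$ is constant. Put $\eta=\tilde p_3/\tilde p_2$, $n=\tilde p_2\tilde p_3/\tilde F$ and $s=\log\tilde F$. The system becomes
\[
 \frac{d\log\eta}{ds}=-\frac2n+4\,\frac{1-\eta}{1+\eta},\qquad
 \frac{dn}{ds}=-n-\frac23\,\frac{1-\eta}{1+\eta},
\]
and $\eta<1$ for $\tilde r>0$. We claim that $n\to0$ and $\eta\to0$ at the end $s_*$ of the maximal interval. If $s_*=\infty$, this is immediate from the equations. If $s_*<\infty$, the decreasing function $n$ must tend to $0$, since otherwise the solution would extend. Then $n\lesssim s_*-s$, so $\int ds/n=\infty$ and $\eta\to0$.

For this solution $\tilde D/\tilde\theta_2=1/\eta$ and $\tilde D\tilde F/\tilde p_2=1/n$. So at some point $\tilde D>100\max\{L,\tilde\theta_2,\tilde p_2/\tilde F\}$. This inequality is \eqref{trap} in the rescaled variables, and it persists for nearby parameters. If $c\ge C_0\max\{b,b^2\}$ with $C_0\ge1$, then $\tilde c=1$ and $L^2,\epsilon_1\le C_0^{-2}$. The lemma follows for large $C_0$.
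\end{proof}

When $b$ is small, the solution is drawn towards $\eta_1=1$ before the term $W$ becomes significant.

\begin{lem}[Small $b$]\label{lem-small}
For $(b,c)\in\mathcal A$ with $b$ small, $1-\ell_1\lesssim b^{1/3}$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem-start} and \ref{lem-c}, we have $c\lesssim b$, and at $r_0$ we have $F\approx b^3$ and $\eta_1\approx1$. Let $s=\log F$. Then $\dot s=\frac14\kappa(1+\eta_1+\eta_3)$ lies between $\frac14\kappa$ and $\frac34\kappa$. Since $a_2\le c+2F$, formula \eqref{kappaW} gives
\[
 W/\kappa\lesssim a_2F^{-1/3}\lesssim g,\qquad\text{where } g=bF^{-1/3}+F^{2/3}.
\]
So by \eqref{xieta} the function $h=\eta_1^{-1}-1$ satisfies
\[
 \frac{dh}{ds}\le-\frac43h+Cg(1+h).
\]
On the range $F(r_0)\le F\le1$, the integral $\int g\,ds$ is bounded. Moreover $g(s')\le e^{(s-s')/3}g(s)$ for $s'\le s$, and $h\lesssim1\lesssim g$ at $r_0$. Gronwall's inequality therefore gives $h\lesssim g$ on this range.

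In particular $da_1/da_2=\eta_1\ge1-Cb^{1/3}$ for $b^2\le F\le b^{1/2}$. At $F=b^2$ we have $a_2\lesssim b$, and at $F=b^{1/2}$ we have $a_2\ge\frac23b^{1/2}$. Thus $\xi_1\ge1-Cb^{1/3}$ at $F=b^{1/2}$, and $\xi_1$ is increasing.
\end{proof}

The next estimate works in the opposite direction. Once $W$ is large, a small ratio stays small.

\begin{lem}\label{lem-freeze}
Given $\delta\in(0,1)$ and $\kappa_0>0$, there is $m_0$ with the following property. Let $(b,c)\in\mathcal A$ and $\{j,k\}=\{1,3\}$. Suppose that for some $\sigma_0$ and $m>0$,
\[
 \kappa(\sigma_0)\le\kappa_0,\qquad \eta_j(\sigma_0)\le\delta\min\{1,m/m_0\}^{\kappa_0},
\]
and $a_2\eta_k\ge me^{\sigma-\sigma_0}$ for all $\sigma\ge\sigma_0$. Then $\ell_j\le2\delta$.
\end{lem}

\begin{proof}
We have $\dot\eta_j\le\kappa_0\eta_j$ for $\sigma\ge\sigma_0$. If $m<m_0$, we replace $\sigma_0$ by $\sigma_0+\log(m_0/m)$. So we may assume that $m\ge m_0$ and $\eta_j(\sigma_0)\le\delta$. Put
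\[
 B=\tfrac\delta2e^{-2(\sigma-\sigma_0)/3},\qquad G=\delta+\int_{\sigma_0}^\sigma B<2\delta .
\]
As long as $\eta_j\le G+B$, we have $\frac d{d\sigma}(\xi_j-G)\le-(\xi_j-G)$, and hence $\xi_j\le G$. At a first point where $\eta_j=G+B$, we would have $\eta_j\ge\delta$ and $\eta_j-\xi_j\ge B$. Then \eqref{xieta} and \eqref{Wlower} would give
\[
 \dot\eta_j\le-\tfrac\delta4(m_0\delta)^{2/3}+\kappa_0<0
\]
for large $m_0$. This is impossible, since $\dot G+\dot B=B/3>0$. So $\xi_j\le G$ for all $\sigma\ge\sigma_0$.
\end{proof}

\begin{lem}[Boundary of $\mathcal A$ and large $b$]\label{lem-large}
The extension of $\ell_3$ by zero is continuous on $(0,\infty)\times[0,\infty)$. For each $x>0$, we have $\ell_1\to0$ as $b\to\infty$, uniformly on the set $\{\ell_3\ge x\}$.
\end{lem}

\begin{proof}
For $\sigma\ge\sigma_0$ we have $a_2\eta_1\ge a_2\xi_1\ge a_1(\sigma_0)e^{\sigma-\sigma_0}$. Lemma \ref{lem-freeze} with $j=3$ therefore gives the following statement.

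\smallskip
$(*)$ \emph{Given $x,\kappa_0,m>0$, there is $\delta'>0$ such that $\ell_3<x$ for every solution which at some point satisfies $\kappa\le\kappa_0$, $a_1\ge m$ and $\eta_3\le\delta'$.}
\smallskip

Let $(b,c)\notin\mathcal A$, and fix $\sigma_1$ in its interval of existence. Then $\inf_{\sigma\ge\sigma_1}\eta_3=0$. Otherwise Lemma \ref{lem-order} would give existence for all $\sigma$, and $\dot\xi_3\ge\eta_3$ would make $\xi_3$ positive. Choose $\kappa_0>\kappa(\sigma_1)$ and $0<m<a_1(\sigma_1)$. For any $x>0$, the three conditions in $(*)$ then hold strictly at some point, and so they hold for nearby parameters. This proves continuity at $(b,c)$.

Now let $b\ge1$ and $\ell_3\ge x$. By Lemmas \ref{lem-start} and \ref{lem-c}, at $r_0$ we have
\[
 a_1\approx1,\qquad a_2\approx b^2,\qquad\kappa\lesssim1,\qquad\eta_1\approx b^{-2}.
\]
By $(*)$, $\eta_3\ge\delta'$ for all $r\ge r_0$, where $\delta'$ depends only on $x$. For any $\delta$, Lemma \ref{lem-freeze} now applies with $j=1$ and $m=\delta'a_2(r_0)$ once $b$ is large enough.
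\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exp}]
By symmetry let $j=1$. An invariant AC expander may be scaled to have $\lambda=1$, and after exchanging the indices $2$ and $3$ it has $c\ge0$. Since $a_3\to\infty$, it lies in $\mathcal A$, and Lemma \ref{lem-AC} gives $q_1<q_2$.

Conversely, let $q_1<\max\{q_2,q_3\}$. We may assume that $q=(y:1:x)$ with $0<y<1$ and $0<x\le1$. Define
\[
 g_1=\ell_3-x,\qquad g_2=(\ell_1-y)\max\{0,\ell_3-\tfrac x2\},
\]
with $g_2=0$ outside $\mathcal A$. Both functions are continuous by Lemmas \ref{lem-AC} and \ref{lem-large}. Consider a rectangle $[b_-,b_+]\times[0,C_0b_+^2]$ with $b_-$ small and $b_+$ large. On the bottom side $g_1=1-x\ge0$, and on the top side $g_1=-x<0$ by Lemma \ref{lem-c}. On the left side $g_2\ge0$ by Lemma \ref{lem-small}, and on the right side $g_2\le0$ by Lemma \ref{lem-large}. By the Poincar\'e--Miranda theorem, $g_1$ and $g_2$ have a common zero. At that point $(b,c)\in\mathcal A$ and $(\ell_1,\ell_3)=(y,x)$.
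\end{proof}

\section{Estimates for small \texorpdfstring{$|t|$}{|t|}}\label{sec-glue}

In this section $(M^\circ,\vp_0)$ is a conifold, $N$ is an AC expander or shrinker with the same cone $\CC$, and $M$ is the resolution by $N$. We construct an approximate flow on $M\times I_T$, invert the linearised Laplacian--DeTurck operator along it, and solve the nonlinear equation. The two signs of $t$ are treated together.

We may assume that the rate of the conifold satisfies $\nu\le1$. Integrating radially from the vertex gives $\vp_0=\vp_\CC+d\beta_0$ near the vertex, with $|\nabla^k\beta_0|=O(R^{1+\nu-k})$. After scaling $\vp_0$ by a large constant, we may assume that the conical chart contains $\{R\le10\}$ and that
\begin{equation}\label{delta}
 |\nabla^k\beta_0|\le\epsilon R^{1+\nu-k}\qquad\text{for }R\le10,\ k\le10 .
\end{equation}
Here $\epsilon>0$ is a small constant which will be fixed in Lemma \ref{lem-inverse}. We extend $R$ to a bounded function on $M$ which is at least $10$ outside this region, and we keep the notation $\rho=(R^2+|t|)^{1/2}$.

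Let $\chi$ be a cut-off function equal to $1$ for $R\le4$ and to $0$ for $R\ge5$. Let $\zeta$ be a smooth function of $R/|t|^{1/2}$ which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Write $\tau_0,\tau_\CC,\tau_N(t)$ for the $2$-forms $\tau$ of $\vp_0,\vp_\CC,\vp_N(t)$, and put $\beta_1=\beta_0+t(\tau_0-\tau_\CC)$. On $\{R<4\}$ define
\[
 \hat\vp=\vp_N(t)+d(\zeta\beta_1),\qquad \hat\tau=\tau_N(t)+\pt_t(\zeta\beta_1),
\]
and on $\{R>3\}$ define
\[
 \hat\tau=\tau_0+\chi\,(\tau_N(t)-\tau_\CC),\qquad\hat\vp=\vp_0+d\int_0^t\hat\tau(t')\,dt' .
\]
For small $|t|$ these definitions agree on the overlap. For small $\epsilon$ and $T$, the forms $\hat\vp(t)$, $t\in I_T$, are closed $\GG_2$ structures on $M$ with $\pt_t\hat\vp=d\hat\tau$.

Around each point $(x,t)$, take a parabolic cylinder whose radius is a small fixed multiple of $\rho(x,t)$, and intersect it with the time interval. After rescaling by $\rho(x,t)^{-1}$, the structures $\hat\vp$ have uniformly bounded geometry on these cylinders, including time derivatives. The same holds for $\vp_N$ on $N\times I$. For $k=0,2$, let $\|\beta\|_{k,\mu}$ be the supremum over all cylinders of $\rho^{-\mu}$ times the scale-invariant parabolic $C^{k+1/2}$ norm of a $2$-form $\beta$. Thus $\|\beta\|_{k,\mu}$ controls $\rho^{l-\mu}|\nabla^l\beta|$ for $l\le k$. We denote the corresponding Banach spaces by $\mathcal H^k_\mu$.

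\begin{lem}\label{lem-error}
Let $\mu<1+\nu$. The error $e=\tau(\hat\vp)-\hat\tau$ satisfies $\|e\|_{0,\mu-2}\to0$ on $M\times I_T$ as $T\to0$.
\end{lem}

\begin{proof}
On $\{R<4\}$ we have $e=\tau(\vp_N+d(\zeta\beta_1))-\tau(\vp_N)-\pt_t(\zeta\beta_1)$. On $\{R>3\}$ the form $e$ is smooth up to $t=0$. Hence
\begin{equation}\label{ebound}
 |\nabla^k\pt_t^le|\lesssim\rho^{\nu-1-k-2l}\quad\text{for all }k,l.
\end{equation}
By construction $e=0$ on $M^\circ\times\{0\}$. Integrating in time where $\rho^2\gg T$, we find that
\[
 \|e\|_{0,\mu-2}\lesssim\sup\,\rho^{1+\nu-\mu}\min\{1,T\rho^{-2}\}^{3/4},
\]
and the right-hand side tends to zero.
\end{proof}

We look for a solution of the form $\hat\vp+d\beta$, where
\begin{equation}\label{betaeq}
 \pt_t\beta=\tau(\hat\vp+d\beta)-\hat\tau+V(d\beta)\lrcorner(\hat\vp+d\beta)-d\big(2\gamma(d\beta)+d^*\beta\big).
\end{equation}
Here $V$, $\gamma$ and $d^*$ are taken with respect to $\hat\vp(t)$. Applying $d$ shows that $\tilde\vp=\hat\vp+d\beta$ solves the Laplacian--DeTurck flow
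\begin{equation}\label{deturck}
 \pt_t\tilde\vp=\Delta_{\tilde\vp}\tilde\vp+\mathcal L_{V(d\beta)}\tilde\vp .
\end{equation}
By Lemma \ref{lem-lin}, equation \eqref{betaeq} can be written as
\begin{equation}\label{PQ}
 P\beta=e+Q(\beta),\qquad P\beta=\pt_t\beta+(dd^*+d^*d)\beta-\Phi(d\beta).
\end{equation}
The remainder $Q(\beta)$ is a sum of contractions $\nabla\beta*\nabla^2\beta$ and $\tau(\hat\vp)*\nabla\beta*\nabla\beta$, with coefficients depending smoothly on $d\beta$. Since $\rho^{2\mu-3}\lesssim\rho^{\mu-2}$ on $M$ for $\mu\ge1$, we have
\begin{equation}\label{Qest}
 \|Q(\beta)-Q(\beta')\|_{0,\mu-2}\lesssim\big(\|\beta\|_{2,\mu}+\|\beta'\|_{2,\mu}\big)\|\beta-\beta'\|_{2,\mu}
\end{equation}
for small $\beta,\beta'$, uniformly in $T$.

Let $P_N$ be the operator in \eqref{PQ} with $\vp_N(t)$ in place of $\hat\vp(t)$. The next lemma takes the place of the exponential decay estimate in \cite{LW}.

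\begin{lem}\label{lem-model}
For all but countably many $\mu\in(1,2)$, the operator $P_N$ has a bounded right inverse $G_N:\mathcal H^0_{\mu-2}(N\times I)\to\mathcal H^2_\mu(N\times I)$. If $N$ is an expander, then $G_Nf$ vanishes on $\CC\times\{0\}$.
\end{lem}

\begin{proof}
The torsion of $\vp_N(t)$ is $O(\rho^{-1})$, while the curvature and the time derivative of the metric are $O(\rho^{-2})$. By the Weitzenb\"ock formula, a solution of $P_N\beta=f$ therefore satisfies
\begin{equation}\label{subsol}
 (\pt_t-\Delta)|\beta|^2\le C_1\rho^{-2}|\beta|^2+\rho^2|f|^2 ,
\end{equation}
where $\Delta=\operatorname{tr}\nabla^2$. On compact subintervals of $I$ the geometry is bounded. So the Cauchy problem is uniquely solvable, and the maximum principle holds, in the class of polynomial growth. We also have $|\Delta R^a|\lesssim R^{a-2}$ on $\{R^2\ge|t|\}$ for each fixed $a$.

\emph{Step 1: the spectral gap.} For an expander put $(t_0,\Lambda,m)=(1,2,0)$, and for a shrinker put $(t_0,\Lambda,m)=(-1,\frac12,2)$. In both cases the times $t_n=\Lambda^{2n}t_0$, $n\in\Z$, increase with $n$, and $\Lambda^m<\Lambda^\mu$ for $\mu\in(1,2)$.

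Let $\mathcal B$ be the Banach space of continuous $2$-forms on $N$ with norm $\sup\rho^{-m}|\beta|$, computed at time $t_0$. Define a bounded operator $U$ on $\mathcal B$ by solving $P_N\beta=0$ from time $t_0$ and setting
\[
 U(\beta(t_0))=\Lambda^{-2}\delta_\Lambda^*\beta(t_1).
\]
Suppose that $\beta(t_0)$ has norm at most $1$. Then $|\beta|\lesssim\rho^m$ on $[t_0,t_1]$, so the right-hand side of \eqref{subsol} is $O(R^{2m-2})$ for $R\ge1$. Choose first $R_0$ and then $K$ large. Then $R^{2m}+K(1+t-t_0)R^{2m-2}$ is an upper barrier for $|\beta|^2$ on $\{R\ge R_0\}$. It follows that
\[
 |U(\beta(t_0))|\le\Lambda^mR^m\big(1+O(R^{-2})\big)\quad\text{as }R\to\infty .
\]
On the other hand, $U$ followed by a compactly supported cut-off is a compact operator, by interior estimates. So for every $\Lambda'>\Lambda^m$, the operator $U$ is the sum of a compact operator and one of norm less than $\Lambda'$. By the analytic Fredholm theorem, its spectrum in $\{|z|>\Lambda^m\}$ is countable. We fix $\mu\in(1,2)$ such that $U_\mu=\Lambda^{-\mu}U$ has no spectrum on the unit circle.

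\emph{Step 2: the solution.} Let $\|f\|_{0,\mu-2}\le1$, and put $x_n=\Lambda^{-(2+\mu)n}\delta_{\Lambda^n}^*\beta(t_n)$. By self-similarity, the equation $P_N\beta=f$ amounts to
\[
 x_{n+1}=U_\mu x_n+y_n .
\]
Here $y_n$ is the rescaled value at $t_{n+1}$ of the solution with source $f$ and zero data at $t_n$. The $y_n$ are bounded in $\mathcal B$, because $\mu-2\le m$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections of $U_\mu$ for the inside and the outside of the unit circle. Then
\[
 x_n=\sum_{l<n}U_\mu^{\,n-1-l}\Pi_-y_l-\sum_{l\ge n}U_\mu^{\,n-1-l}\Pi_+y_l
\]
is a bounded solution. We obtain a solution $\beta=G_Nf$ on $N\times I$, linear in $f$, with
\begin{equation}\label{crude}
 |\beta|\lesssim\rho^m|t|^{(\mu-m)/2}.
\end{equation}

\emph{Step 3: the weighted bound.} For an expander, \eqref{crude} says that $|\beta|\lesssim t^{\mu/2}\le\rho^\mu$, and in particular $\beta$ vanishes at $t=0$.

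For a shrinker, put $\psi_a=R^{2a}+KtR^{2a-2}$ for $a\in\{\mu,2\}$. If $K$ is large, then on $\{R^2\ge2K|t|\}$ we have
\[
 \tfrac12R^{2a}\le\psi_a\le R^{2a},\qquad(\pt_t-\Delta-C_1\rho^{-2})\psi_a\ge R^{2a-2}.
\]
On $\{R^2\le2K|t|\}$, the bound \eqref{crude} already gives $|\beta|\lesssim\rho^\mu$. On the remaining region, apply the maximum principle to \eqref{subsol} from a time $t_*<0$ onwards. This gives $|\beta|^2\lesssim\psi_\mu+|t_*|^{\mu-2}\psi_2$. Letting $t_*\to-\infty$, we get $|\beta|\lesssim\rho^\mu$ everywhere.

In both cases, Schauder estimates on the rescaled cylinders now give $\|\beta\|_{2,\mu}\lesssim1$. For an expander, we use the zero initial value on the cylinders which meet $t=0$.
\end{proof}

From now on we fix such a $\mu$ in $(1,1+\nu)$.

\begin{lem}\label{lem-inverse}
If $\epsilon$ and then $T$ are small enough, $P$ has a right inverse $G:\mathcal H^0_{\mu-2}(M\times I_T)\to\mathcal H^2_\mu(M\times I_T)$ whose norm is bounded independently of $T$. If $N$ is an expander, then $Gf$ vanishes on $M^\circ\times\{0\}$.
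\end{lem}

\begin{proof}
Given $f$, regard $\chi f$ as a form on $N\times I_T$. Extend it to $|t|>T$ by taking its value at $|t|=T$ and multiplying by $\vartheta(|t|/\max\{T,R^2\})$, where the cut-off $\vartheta$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. This extension is bounded uniformly in $T$. Let $v$ be its image under $G_N$.

Let $\chi_1$ be a cut-off equal to $1$ for $R\le5$ and to $0$ for $R\ge6$. The form $f'=(1-\chi)f-[P,\chi_1]v$ is supported in $\{R\ge4\}$. Choose a heat-type operator $P'$ on $M$, independent of $T$ and smooth up to $t=0$, which equals $P$ on $\{R\ge1\}$. Solve $P'v'=f'$ with zero data at the left endpoint of $I_T$. The $C^{2+1/2}$ norm of $v'$ is bounded by a uniform multiple of $\|f\|_{0,\mu-2}$. Because the data vanish, the $C^{1/2}$ norms of $v'$ and $\nabla v'$ are $o(1)\|f\|_{0,\mu-2}$ as $T\to0$.

Let $\chi_2$ vanish for $R\le2$ and equal $1$ for $R\ge3$. Then
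\[
 P(\chi_1v+\chi_2v')=f+\chi_1(P-P_N)v+[P,\chi_2]v'.
\]
By \eqref{delta} and the definition of $\hat\vp$, the last two terms have norm at most $(C\epsilon+o(1))\|f\|_{0,\mu-2}$, where $C$ depends only on $N$, $\mu$ and the cut-offs. Fix $\epsilon$ with $C\epsilon\le\frac14$. For small $T$, a Neumann series gives $G$.
\end{proof}

We can now solve the flow. The first case of the following proposition is Theorem \ref{thm-out}.

\begin{prop}\label{prop-glue}
For some $T>0$ there is a Laplacian flow on $M\times I_T$ which is modelled on $N$ and tends to a conifold $(M^\circ,\vp_0')$ with cone $\CC$. If $N$ is an expander, then $\vp_0'=\vp_0$. If $N$ is a shrinker, then $\vp_0'-\vp_0$ is exact.
\end{prop}

\begin{proof}
By Lemmas \ref{lem-error} and \ref{lem-inverse} and the estimate \eqref{Qest}, the map $f\mapsto e+Q(Gf)$ is a contraction of a small ball in $\mathcal H^0_{\mu-2}$ when $T$ is small. If $f$ is its fixed point, then $\beta=Gf$ solves \eqref{betaeq}.

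Since $d\beta$ is small, \eqref{betaeq} is a strongly parabolic quasilinear system. We halve $T$ and apply higher Schauder estimates on the rescaled cylinders, using \eqref{ebound}. This shows that $\beta$ is smooth, that it is smooth up to $t=0$ over $M^\circ$, and that
\begin{equation}\label{final}
 |\nabla^k\beta|\lesssim\rho^{\mu-k}\quad\text{for all }k.
\end{equation}
Hence $\tilde\vp=\hat\vp+d\beta$ converges locally smoothly on $M^\circ$ to $\vp_0'=\vp_0+d\beta(0)$. This is a conifold with cone $\CC$ and rate $\mu-1>0$. For an expander, $\beta(0)=0$.

By \eqref{final}, the curvature of $\tilde\vp$ is $O(\rho^{-2})$, and $|\nabla^k(\tilde\vp-\vp_N)|\lesssim\rho^{\mu-1-k}$ on $\{R<4\}$. In particular, for $0<a\le1$ the set $\{R\le a\}$ has diameter $O(a+|t|^{1/2})$. These facts give properties (2) and (3) of Definition \ref{def-model}, which are invariant under diffeomorphisms.

It remains to remove the gauge. Fix $t_1\in I_T$, and let $\Psi_t$ be the diffeomorphisms of the compact manifold $M$ generated by $-V(d\beta)$, with $\Psi_{t_1}=\mathrm{id}$. By \eqref{deturck}, $\vp(t)=\Psi_t^*\tilde\vp(t)$ solves \eqref{flow}. The vector field is smooth up to $t=0$ over $M^\circ$. So each point of $M^\circ$ is the value at $t=0$ of a unique integral curve, and this curve extends over $I_T$. We obtain open embeddings $\iota_t:M^\circ\to M$ which converge locally smoothly to the inclusion as $t\to0$, and which satisfy $\iota_t=\Psi_t\circ\iota_{t_1}$. Therefore $\iota_{t_1}^*\vp(t)=\iota_t^*\tilde\vp(t)\to\vp_0'$, which is property (1).
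\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

It remains to construct conifolds with cones $\CC_q$ and to compare their three resolutions. We first show that a coassociative $\CP^2$ can be replaced by any of these cones, and then give an example.

A $4$-dimensional submanifold $Z$ is \emph{coassociative} if $\vp$ restricts to zero on it. We orient $Z$ so that $v\mapsto(v\lrcorner\vp)|_Z$ identifies its normal bundle with $\Lambda^2_-T^*Z$. A coassociative $\CP^2$ is called \emph{positive} if its intersection form is positive in this orientation. The zero section of the shrinker on $N_1=\Lambda^2_-\CP^2$ is an example.

\begin{lem}\label{lem-insert}
Let $(M,\vp)$ be a compact manifold with a closed $\GG_2$ structure, and let $Z\subset M$ be a positive coassociative $\CP^2$. Then the end of $M^\circ=M\setminus Z$ can be identified with $(0,1)\times\FF$ so that $S_1$ is the normal sphere of $Z$. For every $q$, there is a conifold structure on $M^\circ$ with cone $\CC_q$ in this identification.
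\end{lem}

\begin{proof}
Along $Z$, a positive $3$-form which restricts to zero on $TZ$ and induces the given orientation is equivalent to three pieces of data: a metric $g$ on $Z$, a complement $E$ to $TZ$, and an isomorphism $E\to\Lambda^2_-(g)$. The form is the pull-back of the standard one on $TZ\oplus\Lambda^2_-(g)$.

Identify $Z$ with the zero section of $N_1$, preserving orientations. Join the metric induced by $\vp$ to the metric induced by the shrinker $\vp_{\rm sh}$ by a path $g_s$, $s\in[0,1]$. Keep $E$ fixed, and extend the given isomorphism to a path $E\to\Lambda^2_-(g_s)$. This gives a path $A_s$ of positive $3$-forms along $Z$ which restrict to zero on $TZ$. The isomorphism at $s=1$ lets us identify a tubular neighbourhood of $Z$ with one in $N_1$ so that $A_1=\vp_{\rm sh}$ along $Z$. Extend the $A_s$ smoothly to this neighbourhood, with $A_0=\vp$ and $A_1=\vp_{\rm sh}$.

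Let $H$ be the fibrewise radial homotopy operator, and put $\beta_s=HA_s$. Forms in the image of $H$ vanish at the points of $Z$, and $d\beta_s=A_s-H\,dA_s$. Thus $d\beta_0=\vp$, $d\beta_1=\vp_{\rm sh}$, and every $d\beta_s$ is positive on a fixed neighbourhood of $Z$. Moreover $\pt_s\beta_s=O(r)$, where $r$ is the distance to $Z$.

We now use the logarithmic cut-off from Gromov's local flexibility lemma (see \cite{BH}). Choose a function $s(r)$ equal to $1$ near $r=0$ and to $0$ outside a small interval, with $|rs'(r)|$ as small as we please. Then
\[
 d(\beta_{s(r)})=(d\beta_s)|_{s=s(r)}+s'(r)\,dr\wedge\pt_s\beta_s
\]
is positive. It extends by $\vp$ to a closed $\GG_2$ structure on $M$ which equals $\vp_{\rm sh}$ near $Z$.

Near $Z$ this structure is given by the curve \eqref{shrinker}, which starts at the origin and has increasing components. Replace a short initial arc by a smooth arc with $a_i'>0$ which leaves the origin along the ray in the direction $q$. By \eqref{ansatz}, we obtain a closed $\GG_2$ structure on $M^\circ$ which equals $\vp_{\CC_q}$ near the end.
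\end{proof}

The following example is a variant of the quotients of $T^3\times K3$ considered by Joyce and Karigiannis \cite{JK}. We need only a closed $\GG_2$ structure, which can be constructed directly.

\begin{lem}\label{lem-example}
There is a compact manifold $M$ with a closed $\GG_2$ structure which contains a positive coassociative $Z\cong\CP^2$, such that $Z$ is a retract of $M$ and some embedded $3$-torus meets $Z$ transversally in exactly one point.
\end{lem}

\begin{proof}
Let $\mathcal Q\subset\CP^3$ be the quadric $z_0^2=z_1^2+z_2^2+z_3^2$. Choose a positive definite real quartic form $h$ which cuts out a smooth curve on $\mathcal Q$. The double cover $Y=\{w^2=h(z)\}$ of $\mathcal Q$ is a K3 surface. Let $\jmath_1$ be the covering involution, let $\jmath_2$ be complex conjugation, and let $\Gamma\cong\Z_2^2$ be the group they generate. Since $h>0$ at real points, $\jmath_1\jmath_2$ acts freely. So the fixed surfaces of $\jmath_1$ and $\jmath_2$ are disjoint.

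The Ricci-flat K\"ahler metric in the hyperplane class \cite{Yau} is $\Gamma$-invariant by uniqueness. After choosing the phase of the holomorphic $2$-form, $\jmath_1$ and $\jmath_2$ act on the hyperk\"ahler triple $(\varpi_1,\varpi_2,\varpi_3)$ with signs $(+,-,-)$ and $(-,+,-)$. Let them act with the same signs on the coordinates of $T^3=\R^3/\Z^3$. The $\GG_2$ structure
\[
 \vp=-dx^1\wedge dx^2\wedge dx^3+\sum dx^i\wedge\varpi_i
\]
then descends to the orbifold $(T^3\times Y)/\Gamma$.

To resolve the fixed set of $\jmath_1$, write $\vp=dx^1\wedge\omega+\operatorname{Re}\Omega$, where
\[
 \omega=\varpi_1+dx^3\wedge dx^2,\qquad \Omega=(dx^2-i\,dx^3)\wedge(\varpi_2+i\varpi_3).
\]
The K\"ahler orbifold $(T^2\times Y)/\jmath_1$ has transverse $A_1$ singularities along smooth curves. Its blow-up along these curves is smooth and crepant, so $\Omega$ lifts to a holomorphic volume form.

The blow-up has a K\"ahler form $\tilde\omega$ equal to $\omega$ outside any given neighbourhood of the exceptional divisor $\mathcal E$. To see this, take a function $v_1$ supported in that neighbourhood, with a logarithmic pole along $\mathcal E$ and with $\omega+i\pt\bar\pt v_1>0$ off $\mathcal E$. For small $\epsilon$ the class $[\omega]-\epsilon[\mathcal E]$ contains a K\"ahler form. Off $\mathcal E$ it equals $\omega+i\pt\bar\pt v_2$, where $v_2-v_1\to+\infty$ along $\mathcal E$. For large $C$, a regularised maximum of $v_1$ and $v_2-C$ is a potential for $\tilde\omega-\omega$. By averaging we arrange that $\jmath_2^*\tilde\omega=-\tilde\omega$.

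Now $dx^1\wedge\tilde\omega+\operatorname{Re}\Omega$ is a closed $\GG_2$ structure. It is invariant under $\jmath_2$, which acts freely on the modified region. The fixed set of $\jmath_2$ is resolved in the same way, after permuting the indices cyclically. We take the two modified regions to lie over small disjoint neighbourhoods of the fixed surfaces in $Y$. The result is a compact manifold $M$ with a closed $\GG_2$ structure.

Let $Z$ be the strict transform of $(\{0\}\times Y)/\Gamma$. In each modified region, $Z$ is locally the product of a point of the circle and a smooth complex surface. Hence $Z$ is smooth and coassociative. It is the branched quotient $Y/\Gamma$, which is the quotient of $\mathcal Q$ by conjugation. On $\mathcal Q\cong\CP^1\times\CP^1$, conjugation is $(z,z')\mapsto(\bar z',\bar z)$. So $Z$ is diffeomorphic to $\operatorname{Sym}^2\CP^1=\CP^2$.

The space $H^2(Z;\R)=H^2(Y;\R)^\Gamma$ is orthogonal to the classes $[\varpi_i]$, so it is negative definite for the complex orientation of $Y$. The forms $v\lrcorner\vp$ restrict to combinations of the $\varpi_i$, so the coassociative orientation is the opposite one. Thus $Z$ is positive.

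The composite $M\to(T^3\times Y)/\Gamma\to Y/\Gamma\cong Z$ is a retraction. Finally, for $y\in Y$ away from the fixed surfaces, $T^3\times\{y\}$ embeds in $M$ and meets $Z$ transversally at the single point $(0,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $M$ be a compact manifold with a closed $\GG_2$ structure and a positive coassociative $Z\cong\CP^2$. Put $M^\circ=M\setminus Z$. Let $M_j$ be the compact manifold obtained by closing the end of $M^\circ$ with the disc bundle in $N_j$, so that $M_1=M$.

Given $\{i,j,k\}=\{1,2,3\}$, take $q_i=4$ and $q_j=q_k=1$. Lemma \ref{lem-insert} makes $M^\circ$ a conifold with cone $\CC_q$. By Theorem \ref{thm-known} and the symmetry in the indices, $N_i$ carries an AC shrinker with this cone. Proposition \ref{prop-glue} gives a Laplacian flow on $M_i\times[-T,0)$ which is modelled on the shrinker and tends to a conifold $(M^\circ,\vp_0')$, again with cone $\CC_q$.

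Since $q_j,q_k<q_i$, Theorem \ref{thm-exp} gives AC expanders with cone $\CC_q$ on both $N_j$ and $N_k$. Apply Theorem \ref{thm-out} to $(M^\circ,\vp_0')$ with each of them. After decreasing $T$, we obtain the required flows on $M_j\times(0,T]$ and $M_k\times(0,T]$.

It remains to check \eqref{betti} when $M$ is the manifold of Lemma \ref{lem-example}. The exact sequence of the pair $(M_j,M^\circ)$ and the Thom isomorphism give
\[
 H_2(M_j;\Q)=H_2(M^\circ;\Q)\big/\Q[S_j].
\]
The normal sphere $S_1$ bounds a punctured $3$-torus in $M^\circ$, so $b_2(M_1)=b_2(M^\circ)$. The spheres $S_2$ and $S_3$ project onto projective lines in $Z$. These lines are nonzero in $H_2(M;\Q)$, because $Z$ is a retract of $M$. Hence $[S_2]$ and $[S_3]$ are nonzero in $H_2(M^\circ;\Q)$, and $b_2(M_2)=b_2(M_3)=b_2(M^\circ)-1$.
\end{proof}

\end{document}
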